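\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\h}{\mathsf h}
\newcommand{\sD}{\mathsf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lex}{L^{\rm ex}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Local equilibrium and large deviations]{Local equilibrium and nonequilibrium large deviations for additive functionals of non-gradient exclusion processes with Glauber dynamics}
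\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider exclusion processes with arbitrary positive local rates that are reversible for the Bernoulli measures, combined with an arbitrary local Glauber dynamics. We assume no duality, attractiveness, gradient condition or smallness. In every dimension and from every initial configuration, the law of the process near a prescribed site at a prescribed time approaches local equilibrium at a polynomial rate. In dimensions $d\ge3$ we prove a Donsker--Varadhan large deviation principle out of equilibrium, which gives sample path large deviations for every local additive functional. Both results come from a De Giorgi--Nash estimate for the particle system itself.
\end{abstract}

\maketitle

\section{Introduction}

An exclusion process is a system of random walks in which no two particles may share a site. De Masi, Ferrari and Lebowitz \cite{DFL} added slow creation and annihilation of particles to the symmetric simple exclusion process (SSEP) and obtained reaction-diffusion equations in the limit. If the jump rates depend on the surrounding configuration, the model is in general neither self-dual, nor attractive, nor of gradient type. Its hydrodynamic limit was proved in \cite{FUY,VY} without the Glauber part and in \cite{Fu} with it.

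Our subject is the behavior of this process near one site, and in particular its additive functionals. These are well understood for stationary processes. We refer to \cite{KV,GJ,GYZ} for fluctuations and to \cite{GQ1,GQ2} for moderate deviations. Large deviations for the occupation time of the stationary SSEP were obtained in \cite{La92,CLL}, and the general theory for reversible processes is in \cite{DV,Wu}. Out of equilibrium, fluctuations are known for the SSEP through duality \cite{EFX,XZ} and for the weakly asymmetric process in dimension one \cite{FX}. Zhao \cite{Zh} studied the SSEP with a weakly interacting Glauber dynamics. He proved a central limit theorem in $d=2$ and moderate deviations in $d=1$. He asked about higher dimensions, about general additive functionals, and for a method that does without correlation estimates. Seo and Tsunoda \cite{ST} recently proved large deviations for additive functionals of stationary one-dimensional systems, and explained why their argument is confined to $d=1$.

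For general rates the difficulty appears already at the level of the law of large numbers. Entropy methods describe averages over all the sites of the torus, and say nothing about a given site. Convergence to the Bernoulli measure at a given site and time is called conservation of local equilibrium \cite[Chapters 1 and 9]{KL}. The proofs we know of use duality or correlation functions, as in \cite{DFL}, or attractiveness, as in \cite{La93}.

Our first main result is conservation of local equilibrium for general rates in every dimension (Theorems \ref{thm:rate} and \ref{thm:local}). The estimate behind it has a polynomial rate and is uniform over all initial configurations. The law of large numbers for additive functionals follows.

Our second main result is a large deviation principle for the occupation measure of the process in $d\ge3$ (Theorem \ref{thm:ldp}). The initial profile is arbitrary and the initial configuration may be deterministic. The rate function is the time integral of the Dirichlet form, restricted to measures whose density at infinity is the hydrodynamic density at the observed point. We know of no earlier large deviation principle for additive functionals from a nonequilibrium profile in $d\ge3$, even for the SSEP.

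Both results rest on a H\"older estimate for the random density, valid on all scales (Theorem \ref{thm:holder}). We prove it by contradiction. If the oscillation of the density fails to decrease from one scale to the next, we condition on this event. This costs little entropy and makes the density deterministic. A local entropy inequality then bounds the Dirichlet form by the square of the oscillation, however small the oscillation is. After dividing by its amplitude, the mean density converges to a solution of a uniformly parabolic equation, which contradicts the theorem of De Giorgi and Nash. The argument applies to every law of finite relative entropy with respect to the process, and this is what gives the large deviations.

Several ideas are borrowed. Localized entropy production goes back to Holley and Stroock \cite{HS} and Fritz \cite{Fr}. Caccioppoli inequalities obtained by averaging over the size of a box appear in the linear equilibrium theory of \cite{GGM,FGW}. Regularity by compactness is the method of Avellaneda and Lin \cite{AL}. From the non-gradient theory we use the variance estimate of \cite{FUY} and the regularity of the diffusion matrix \cite{Be}. We do not obtain central limit theorems or moderate deviations for general rates, and our exponents are not explicit.

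Section \ref{sec:model} contains the model and the statements, and Section \ref{sec:prelim} collects the tools. The energy estimates and the regularity theorem are proved in Sections \ref{sec:energy} and \ref{sec:reg}. Sections \ref{sec:local} and \ref{sec:ldp} treat local equilibrium and large deviations.

\section{Model and results}\label{sec:model}

Let $\T_n^d=\Z^d/n\Z^d$, $\Omega_n^d=\{0,1\}^{\T_n^d}$ and $\Omega=\{0,1\}^{\Z^d}$. We view $\Omega_n^d$ as a subset of $\Omega$ by periodic extension, and write $\tau_x$ for the translations. For an unordered nearest neighbor bond $b=\{x,y\}$, the configuration $\eta^b$ is $\eta$ with $\eta_x$ and $\eta_y$ exchanged. The configuration $\eta^x$ is $\eta$ with $\eta_x$ flipped. Put $\pi_bf(\eta)=f(\eta^b)-f(\eta)$ and $\pi_xf(\eta)=f(\eta^x)-f(\eta)$. The process $\eta(s)$ has generator
\[
\cL_n=\Lex+n^{-2}L^{\rm r},\qquad \Lex=\sum_bc_b\pi_b,\qquad L^{\rm r}=\sum_xc_x\pi_x .
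\]
Time is microscopic, so macroscopic time $t$ corresponds to $s=tn^2$. The assumptions on the rates are the following.
\begin{itemize}
\item[(i)] $c_{x,x+e_i}=\tau_xc_{0,e_i}$, where $c_{0,e_i}$ is local, strictly positive, and independent of $\eta_0$ and $\eta_{e_i}$.
\item[(ii)] $c_x=\tau_xc_0$, where $c_0$ is local and nonnegative.
\end{itemize}
By (i), $\Lex$ is symmetric for each Bernoulli product measure $\nu_\rho$. The model of \cite{Zh} has $c_b\equiv1$ and a particular $c_0$. The law of the process is denoted by $\P$ and its expectation by $\E$.

Let $\La_r=\{x:|x|_\infty\le r\}$. We write $\eta^U$ for the average of $\eta$ over a set $U$, and $\eta^r=\eta^{\La_r}$. For a local function $f$, let $\varphi_f(\rho)=\nu_\rho(f)$. We fix $r_0\ge2$ and $0<c_-\le c_+$ such that $c_{x,y}$ and $c_x$ depend only on the sites of $x+\La_{r_0}$, $c_-\le c_b\le c_+$ and $c_x\le c_+$. Unless indicated, constants $c,C$ depend only on $d$ and the rates.

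The hydrodynamic equation is
\begin{equation}\label{eq:pde}
\partial_t\rho=\nabla\cdot(\sD(\rho)\nabla\rho)+F(\rho),\qquad\rho(0,\cdot)=\rho_0,
\end{equation}
where $F(\rho)=\nu_\rho(c_0(1-2\eta_0))$ and
\[
\xi\cdot\sD(\rho)\xi=\frac1{2\rho(1-\rho)}\inf_{g\text{ local}}\sum_{i=1}^d\nu_\rho\Big[c_{0,e_i}\Big(\xi_i(\eta_{e_i}-\eta_0)-\pi_{0,e_i}\sum_x\tau_xg\Big)^2\Big].
\]
The symmetric matrix $\sD$ is smooth on $[0,1]$ \cite{Be} and satisfies $c_-\le\sD\le c_+$ \cite{Fu}. For measurable $\rho_0:\T^d\to[0,1]$, we denote by $\rho(t,u)$ the weak solution of \eqref{eq:pde}. It is continuous for $t>0$, see Subsection \ref{sub:pde}. Initial laws $\mu_n$ are \emph{associated with} $\rho_0$ if, for every continuous $G$ and $\eps>0$,
\begin{equation}\label{eq:assoc}
\mu_n\Big(\Big|n^{-d}\sum_xG(\tfrac xn)\eta_x-\int G\rho_0\Big|>\eps\Big)\longrightarrow0 .
\end{equation}

\subsection{Local equilibrium}
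We begin with the regularity estimate.

\begin{theorem}\label{thm:holder}
Let $d\ge1$. There are $\alpha>0$ and $C<\infty$ with the following property. Let $2\le r\le R\le n/20$, where $r$ and $R$ are powers of two, and let $t\ge R^2$ and $\lambda\ge0$. For every initial configuration, with probability at least $1-e^{-\lambda}$,
\[
|\eta^U(s)-\eta^{U'}(s')|\le C\Big(\frac rR\Big)^\alpha+C\sqrt{\frac{\lambda+\log r}{r^d}}
\]
for all $s,s'\in[t-r^2,t]$ and all cubes $U,U'\subset\La_r$ of side at least $r$.
\end{theorem}

The first term is the modulus of continuity of a parabolic equation. Up to the logarithm, the second is the size of equilibrium fluctuations.

\begin{theorem}\label{thm:rate}
Let $d\ge1$. There are $\gamma>0$ and $C<\infty$ with the following property. Let $1\le R\le n/20$, $t\ge R^2$, $\sqrt R\le\ell\le R$ and $k\ge1$. For every initial configuration and every $f:\{0,1\}^{\La_k}\to[-1,1]$,
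\[
\big|\E[f(\eta(t))]-\E[\varphi_f(\eta^\ell(t))]\big|\le Ck^{d+1}(\ell/R)^\gamma .
\]
\end{theorem}

\begin{remark}
Take $\ell=\sqrt R$. Then on a box of polynomially growing size, the law of $\eta(t)$ is polynomially close in total variation to a mixture of Bernoulli measures. Letting $n\to\infty$ gives the same estimate for the exchange dynamics on $\Z^d$, with $R=\sqrt t$.
\end{remark}

\begin{theorem}\label{thm:local}
Let $d\ge1$ and let the initial laws be associated with $\rho_0$. If $t>0$ and $x_n/n\to u$, then the law of $\tau_{x_n}\eta(tn^2)$ converges weakly to $\nu_{\rho(t,u)}$. Moreover, for every local $f$ and $T>0$,
\[
\lim_{n\to\infty}\E\Big|\int_0^T\big\{f(\eta(tn^2))-\varphi_f(\rho(t,0))\big\}dt\Big|=0 .
\]
\end{theorem}

\subsection{Large deviations}
Fix $T>0$. Let $\mathcal M$ be the space of measures $\Pi=dt\otimes m_t$ on $[0,T]\times\Omega$, where each $m_t$ is a probability measure. It is compact in the weak topology. The occupation measure of the process is
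\[
\Pi^n=dt\otimes\delta_{\eta(tn^2)}\in\mathcal M .
\]
A probability measure $m$ on $\Omega$ \emph{has density} $\rho$ if $\eta^r\to\rho$ $m$-almost surely. With $m^b$ the image of $m$ under $\eta\mapsto\eta^b$, its Dirichlet form is
\[
\cE(m)=\frac12\sum_b\int c_b\big(\sqrt{dm^b}-\sqrt{dm}\big)^2 .
\]
We do not require $m\ll\nu_\rho$. Define
\[
\cI(\Pi)=\begin{cases}\int_0^T\cE(m_t)\,dt&\text{if $m_t$ has density $\rho(t,0)$ for a.e.\ $t$,}\\+\infty&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm:ldp}
Let $d\ge3$ and $0<\int\rho_0<1$. Assume that the probabilities in \eqref{eq:assoc} are $o(e^{-An^2})$ for every $A$. Then $\cI$ is lower semicontinuous, and for every closed $\mathcal C\subset\mathcal M$ and open $\mathcal O\subset\mathcal M$,
\[
\limsup_{n\to\infty}\frac1{n^2}\log\P(\Pi^n\in\mathcal C)\le-\inf_{\mathcal C}\cI,\qquad
\liminf_{n\to\infty}\frac1{n^2}\log\P(\Pi^n\in\mathcal O)\ge-\inf_{\mathcal O}\cI .
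\]
\end{theorem}

The hypothesis holds for deterministic configurations associated with $\rho_0$. Since $n^d\gg n^2$, it also holds for product measures with a continuous profile, and in particular for the initial law of \cite{Zh}. By de Finetti's theorem, $\cI$ vanishes only at $m_t=\nu_{\rho(t,0)}$.

\begin{corollary}\label{cor:add}
Under the assumptions of Theorem \ref{thm:ldp}, let $f$ be any local function and $\Gamma_f^n(t)=\int_0^tf(\eta(sn^2))ds$. Then $\Gamma^n_f$ satisfies the large deviation principle in $C([0,T],\R)$ with speed $n^2$. The rate of an absolutely continuous path $z$ with $z(0)=0$ is
\[
\int_0^TI_f(\rho(t,0),z'(t))\,dt,\qquad I_f(\rho,v)=\inf\{\cE(m):m\text{ has density }\rho,\ m(f)=v\},
\]
and all other paths have infinite rate. Moreover,
\[
\lim_{n\to\infty}\frac1{n^2}\log\E\big[e^{n^2\Gamma_f^n(T)}\big]=\int_0^T\lambda_f(\rho(t,0))\,dt,
\]
where $\lambda_f(\rho)$ is the top of the spectrum of $\Lex+f$ in $L^2(\Omega,\nu_\rho)$.
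\end{corollary}

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and states the results that we take from the literature.

\subsection{Hellinger distance}
For finite measures let $\h(\mu,\mu')^2=\int(\sqrt{d\mu}-\sqrt{d\mu'})^2$. Then $\h$ is a metric, and $\h^2$ is jointly convex and lower semicontinuous. It decreases when one Markov kernel is applied to both measures, which we call data processing. For $p,q\in[0,1]$, the symbols $\h(p,q)$ and $H(p|q)$ denote the distance and the relative entropy of the Bernoulli laws. We have $|p-q|\le\h(p,q)\le\sqrt{2|p-q|}$.

Let $\mu_\La$ be the marginal of $\mu$ on $\La$. For $b\subset\La$ put
\[
D_b(\mu;\La)=\h(\mu_\La,\mu^b_\La)^2,\qquad D(\mu;\La)=\sum_{b\subset\La}D_b(\mu;\La),\qquad H_\rho(\mu;\La)=H(\mu_\La|\nu_\rho).
\]
These quantities increase with $\La$ and are convex in $\mu$. If $g$ depends only on the sites of $\La$ and $g(\eta^b)=-g(\eta)$, the Cauchy--Schwarz inequality gives
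\begin{equation}\label{eq:odd}
|\mu(g)|\le\mu(g^2)^{1/2}D_b(\mu;\La)^{1/2}.
\end{equation}
If a permutation $\sigma$ of $\La$ is the product of the transpositions $b_1,\dots,b_k$, the triangle inequality gives
\begin{equation}\label{eq:perm}
\h(\mu_\La,\sigma\mu_\La)\le\sum_{i\le k}D_{b_i}(\mu;\La)^{1/2}.
\end{equation}

\subsection{Changes of measure}
A \emph{law} is any probability measure $Q$ on $\Omega_n^d$-valued c\`adl\`ag paths, and $Q_s$ is its marginal at time $s$. For $I=[s_1,s_2]$, let $K_I(Q)$ be the relative entropy of the restriction of $Q$ to $I$, with respect to the Markov process started from $Q_{s_1}$ at time $s_1$. By the chain rule, $K_I$ is increasing and superadditive in $I$. It is convex in $Q$, and $K_I(\P(\cdot|B))\le-\log\P(B)$.

Let $Z$ be a function of the path with $N$ possible values, and $Q^z=Q(\cdot|Z=z)$. Conditioning on $Z$ raises the mean relative entropy by a mutual information, which is at most $\log N$. Hence
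\begin{equation}\label{eq:cond}
\sum_zQ(Z=z)K_I(Q^z)\le K_I(Q)+\log N .
\end{equation}

Let $G(s,\eta)$ be absolutely continuous in $s$. The entropy inequality, applied to the exponential martingale of $G$, gives
\begin{equation}\label{eq:exp}
\big[Q_s(G(s,\cdot))\big]_{s_1}^{s_2}-\int_IQ_s\big(\partial_sG+e^{-G}\cL_ne^G\big)ds\le K_I(Q).
\end{equation}
Taking multiples of indicator functions and using superadditivity, we see that $s\mapsto Q_s$ is absolutely continuous when $K_I(Q)<\infty$. If the jumps of $\lambda G$ are at most one, then \eqref{eq:exp} for $\pm\lambda G$ gives
\begin{equation}\label{eq:lin}
\Big|\big[Q_s(G)\big]_{s_1}^{s_2}-\int_IQ_s(\partial_sG+\cL_nG)ds\Big|\le\frac{K_I(Q)}\lambda+\lambda\int_IQ_s(\Gamma G)ds,
\end{equation}
where $\Gamma G=\sum_bc_b(\pi_bG)^2+n^{-2}\sum_xc_x(\pi_xG)^2$.

\subsection{Gradient replacement}
Let $W=(c_{0,e_i}(\eta_0-\eta_{e_i}))_{i\le d}$ be the current and $\nabla\eta=(\eta_{e_i}-\eta_0)_{i\le d}$. For a local $g:\Omega\to\R^d$ and $p\in[0,1]$, put
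\[
V_{\ell,g,p}=\frac1{|\La_{\ell'}|}\sum_{x\in\La_{\ell'}}\tau_x\big(W-\Lex g+\sD(p)\nabla\eta\big).
\]
Here $\ell-\ell'$ is a constant depending on $g$, so large that $V_{\ell,g,p}$ depends only on $\La_\ell$. Let $\nu_{\ell,N}$ be the uniform measure on the configurations of $N$ particles in $\La_\ell$, and
\[
\|V\|_{\ell,N}=\sup\Big\{|\nu_{\ell,N}(VG)|:\sum_{b\subset\La_\ell}\nu_{\ell,N}((\pi_bG)^2)\le1\Big\}.
\]
The variance estimate of Funaki, Uchiyama and Yau \cite[Lemma 2.1 and Section 5]{FUY}, see also \cite[Section 5]{Fu}, states that
\begin{equation}\label{eq:FUY}
\inf_g\ \limsup_{\ell\to\infty}\ \max_N\ |\La_\ell|\,\big\|V_{\ell,g,N/|\La_\ell|}\big\|_{\ell,N}^2=0 .
\end{equation}
There the norm is defined with the rates $c_b$, which gives an equivalent norm. The sums there also include $O(\ell^{d-1})$ bonds near the boundary, whose contribution to \eqref{eq:FUY} is $O(1/\ell)$.

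\begin{lemma}\label{lem:grad}
For every $\kappa>0$ there is a local $g$ such that, for all large $\ell$, all $\mu$ and all $p$,
\[
|\mu(V_{\ell,g,p})|\le C\Big(\kappa+\mu[(\eta^\ell-p)^2]\Big)^{1/2}\Big(\frac{D(\mu;\La_\ell)}{|\La_\ell|}\Big)^{1/2}+C_{\ell,g}D(\mu;\La_\ell).
\]
\end{lemma}

\begin{proof}
Write $V=V_{\ell,g,p}$. The spatial average of $\nabla\eta$ has squared norm at most $C/|\La_\ell|$, and $\sD$ is Lipschitz. By \eqref{eq:FUY} we can therefore arrange that $|\La_\ell|\,\|V\|^2_{\ell,N}\le C(\kappa+(N/|\La_\ell|-p)^2)$. Let $G^2$ be the density of $\mu_{\La_\ell}$, conditioned on $N$ particles, with respect to $\nu_{\ell,N}$. Let $\bar G\le1$ be the mean of $G$. Since $\nu_{\ell,N}(V)=0$,
\[
\nu_{\ell,N}(VG^2)=2\bar G\,\nu_{\ell,N}(VG)+\nu_{\ell,N}(V(G-\bar G)^2).
\]
Bound the first term by the definition of the norm, and the second by the Poincar\'e inequality on the fixed box $\La_\ell$. Then average over $N$ with the Cauchy--Schwarz inequality.
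\end{proof}

\subsection{Parabolic equations}\label{sub:pde}
We use the theorem of De Giorgi and Nash in the following form \cite[Chapter III]{LSU}. Let $A$ be a measurable symmetric matrix with $c_-\le A\le c_+$. Let $u\in L^\infty L^2\cap L^2H^1$ be a weak solution of $\partial_tu=\nabla\cdot(A\nabla u)$ in $(0,1)\times(-1,1)^d$. There are $\alpha_0>0$ and $C$ such that, for $\theta\le1/4$,
\begin{equation}\label{eq:DGN}
\sup_{\mathcal B_\theta}|u|+\theta^{-\alpha_0}\operatorname*{osc}_{\mathcal B_\theta}u\le C\|u\|_{L^1},\qquad \mathcal B_\theta=[1-\theta^2,1]\times[-\theta,\theta]^d .
\end{equation}
For constant $A$ this holds for all distributional solutions in $L^1$, since they are smooth.

A weak solution of \eqref{eq:pde} means a $[0,1]$-valued solution in $L^2([0,T];H^1(\T^d))$. Its existence is part of Lemma \ref{lem:limit}. To see uniqueness, test the equation for the difference $w$ of two solutions $\rho,\rho'$ with $\min(1,w_+/\eps)$. As $\sD$ and $F$ are Lipschitz, the right side is at most $C\eps\int|\nabla\rho'|^2+C\int w_+$. Now let $\eps\to0$ and use Gr\"onwall's inequality. The solution is continuous for $t>0$ by \cite[Chapter III]{LSU}. Since $F(0)\ge0\ge F(1)$, the strong maximum principle gives $0<\rho(t,u)<1$ for $t>0$ when $0<\int\rho_0<1$.

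\section{Energy estimates}\label{sec:energy}

In this section we bound the local entropy and Dirichlet form by the oscillation of the density. The estimates have to be uniform as the density approaches $0$ or $1$. Exchanging particles and holes preserves the class of models, so in the proofs we may take $\rho\le1/2$. For such $\rho$ define
\[
\Psi(p)=\h(p,\rho)^2+p\log_+^2(p/\rho),\qquad p\in[0,1].
\]
This function is convex and satisfies $H(p|\rho)\le C\Psi(p)$. Its square root is Lipschitz for the metric $\h$, with constant $3+\log(1/\rho)$.

\subsection{The entropy flux}
Let $r$ be a large integer, and let $k$ range over the $r$ integers in $[r+r_0,2r+r_0)$. Suppose that $\mu_{\La_{3r}}$ is strictly positive. Let $f_k$ be the density of $\mu_{\La_k}$ with respect to $\nu_\rho$. For $|x|_\infty=k$ put $p_x=\mu(\eta_x=1\,|\,\eta_y,\ y\in\La_k\setminus\{x\})$. For $\beta\in(0,1)$ define
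\begin{equation}\label{eq:G}
G_\mu=\frac\beta{2r}\sum_k\log f_k,\qquad\Sigma(\mu)=\sum_k\sum_{|x|_\infty=k}\mu(\Psi(p_x)).
\end{equation}
Let $\cE(\mu;r)$ be the part of $\cE$ that comes from the bonds $b\subset\La_r$, computed with the marginal on $\La_{r+r_0}$. Then $\cE(\mu;r)\ge\frac12c_-D(\mu;\La_r)$.

\begin{lemma}\label{lem:flux}
Let $\sigma\in(0,1)$ and $r^{-2d}\le\rho\le1/2$, with $r$ large depending on $\beta$. Then
\[
\mu\big(e^{-G_\mu}\Lex e^{G_\mu}\big)\le-\beta\,\cE(\mu;r)+C_\beta\Big(\sigma+\frac1{\sigma r}\Big)\sum_{b\subset\La_{3r},\,b\not\subset\La_r}D_b(\mu;\La_{3r})+\frac{C_\beta}{\sigma r^2}\Sigma(\mu).
\]
\end{lemma}

\begin{proof}
Fix a bond $b$ and write $D_b=D_b(\mu;\La_{3r})$. There is at most one $k=k(b)$ such that $b$ joins a site $x\in\La_k$ to a site outside $\La_k$. Put $w=\beta/(2(1-\beta)r)$. By convexity of the exponential,
\[
e^{\pi_bG_\mu}-1\le\frac\beta r\sum_{k:\,b\subset\La_k}\big(e^{\frac12\pi_b\log f_k}-1\big)+(1-\beta)\big(e^{w\pi_b\log f_{k(b)}}-1\big),
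\]
where the last term is absent if there is no such $k$. Multiply by $c_b$ and integrate.

If $b\subset\La_k$ and $c_b$ depends only on $\La_k$, then
\[
\mu\big[c_b(e^{\frac12\pi_b\log f_k}-1)\big]=-\tfrac12\nu_\rho\big[c_b(\pi_b\sqrt{f_k})^2\big]\le0 .
\]
This is the case for all $k$ when $b\subset\La_r$. By data processing, these bonds contribute at most $-\beta\cE(\mu;r)$. For any other bond, at most $r_0$ values of $k$ with $b\subset\La_k$ are not of this type. For those values, and for $k=k(b)$, Appendix \ref{app:bonds} shows respectively that
\begin{align}
\mu\big[c_b(e^{\frac12\pi_b\log f_k}-1)\big]&\le CD_b,\label{eq:b1}\\
\mu\big[c_b(e^{w\pi_b\log f_k}-1)\big]&\le C\sigma D_b+\frac{Cw^2}\sigma\big(\mu(\Psi(p_x))+D_b\log^2r\big).\label{eq:b2}
\end{align}
Summing over $b$ proves the lemma.
\end{proof}

Let $\delta\le1/8$. We say that $\mu$ is \emph{$(r,a,\rho)$-regular} if $r^{-d}\le a^2\le4$, $a^2/8\le\rho\le1-a^2/8$, and $\mu$-almost surely
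\[
\h(\eta^U,\rho)\le30a\quad\text{for all cubes $U\subset\La_{8r}$ of side at least $8\delta r$}.
\]
The function $\Sigma$ extends continuously to measures that are not strictly positive.

\begin{lemma}\label{lem:trace}
Let $\mu$ be $(r,a,\rho)$-regular, with $\rho\le1/2$ and $r$ large depending on $\delta$. Then
\[
\Sigma(\mu)+H_\rho(\mu;\La_{3r})\le C\delta r^2D(\mu;\La_{8r})+Ca^2r^d,
\]
where $C$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Let $e=\pm e_i$, $S=\{x\in\La_{3r}:x\cdot e=h\}$ and $\mathbb H=\{x\in\La_{8r}:x\cdot e\le h\}$. For $x\in S$, take any set $A_x\subset\mathbb H\setminus\{x\}$ and put $p_x=\mu(\eta_x=1|\eta_{A_x})$. We claim that
\begin{equation}\label{eq:slice}
\sum_{x\in S}\mu(\Psi(p_x))\le C\delta rD(\mu;\La_{8r})+Ca^2r^{d-1}.
\end{equation}
The bound on $\Sigma$ follows by summing over the faces of the boxes $\La_k$. The bound on the entropy follows from the chain rule in lexicographic order, by summing over the slices of $\La_{3r}$.

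For $y\in\La_{8r}\setminus\mathbb H$ let $q_y=\mu(\eta_y=1|\eta_{\mathbb H})$. Write $D_b=D_b(\mu;\La_{8r})$. Data processing gives $\mu[\h(q_y,q_z)^2]\le D_{y,z}$ for bonds outside $\mathbb H$. Cover $S+e$ by faces of at most $C(r/\ell)^{d-1}$ disjoint cubes $U\subset\La_{8r}\setminus\mathbb H$ of side $\ell=\lceil8\delta r\rceil$. The average of $q$ over $U$ is $\mu(\eta^U|\eta_{\mathbb H})$, so it lies within distance $30a$ of $\rho$. Under this condition, Appendix \ref{app:trace} proves the deterministic inequality
\begin{equation}\label{eq:det}
\sum_{y\in\text{a face of }U}\Psi(q_y)\le C\ell\sum_{\{y,z\}\subset U}\h(q_y,q_z)^2+Ca^2\ell^{d-1}.
\end{equation}
Hence \eqref{eq:slice} holds with $q_{x+e}$ in place of $p_x$. By Jensen's inequality it also holds for $p'_x=\mu(\eta_{x+e}=1|\eta_{A_x})$. Finally, $\mu[\h(p_x,p'_x)^2]\le D_{x,x+e}$ by data processing, and $\Psi(p_x)\le2\Psi(p'_x)+C\h(p_x,p'_x)^2\log^2r$. Since $\log^2r\le\delta r$, the claim follows.
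\end{proof}

\subsection{A Caccioppoli inequality}
Put $\eps_0=8^{-d-3}$.

\begin{lemma}\label{lem:cacc}
There are $\delta\le1/8$, $r_1$ and $C$ with the following property. Let $r_1\le r\le n/20$ be an integer, and let $I=[s_1,s_2]$ have length at most $2r^2$. Let $\zeta:I\to[0,1]$ be Lipschitz with $|\zeta'|\le r^{-2}$. If $Q_s$ is $(r,a,\rho)$-regular for all $s\in I$, then
\begin{multline*}
\zeta(s_2)H_\rho(Q_{s_2};\La_r)+\int_I\zeta D(Q_s;\La_r)ds\le\eps_0\int_ID(Q_s;\La_{8r})ds\\
+C\Big(\zeta(s_1)H_\rho(Q_{s_1};\La_{3r})+a^2r^d+\frac{r^{d+2}}{an^2}+K_I(Q)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
We may assume $K_I(Q)<\infty$. Suppose first that the marginals of $Q$ are bounded below, and do not assume regularity. Apply \eqref{eq:exp} to $G=\zeta(s)G_{Q_s}$ with $\beta=1/2$. The mean of $G_{Q_s}$ under $Q_s$ lies between $\frac14H_\rho(Q_s;\La_r)$ and $\frac14H_\rho(Q_s;\La_{3r})$, and the mean of $\partial_sG_{Q_s}$ is zero. For the exchanges we use $e^{\zeta y}-1\le\zeta(e^y-1)$ and Lemma \ref{lem:flux} with $\sigma=\sqrt\delta$. For the flips we use convexity and
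\[
Q_s\big[e^{\frac12\pi_x\log f_k}\big]=\int\sqrt{f_k(\eta)f_k(\eta^x)}\,d\nu_\rho\le\rho^{-1/2}\le3/a .
\]
It follows that, for $r\ge1/\delta$, the left side of the lemma is at most
\begin{multline*}
C\int_I\Big\{\sqrt\delta\,D(Q_s;\La_{3r})+\frac{\Sigma(Q_s)+H_\rho(Q_s;\La_{3r})}{\sqrt\delta\,r^2}+\frac{r^d}{an^2}\Big\}ds\\
+C\zeta(s_1)H_\rho(Q_{s_1};\La_{3r})+CK_I(Q).
\end{multline*}
For general $Q$, mix $Q$ with a small multiple of the Markov law started from $\nu_{1/2}$. This does not increase $K_I$, and all the other terms are continuous in the marginals. So the bound holds for $Q$. Now insert Lemma \ref{lem:trace} and choose $\delta$ with $C\sqrt\delta\le\eps_0$.
\end{proof}

From now on $\delta$ and $r_1$ are fixed. The same argument with $G=\frac12\log(dQ_s/d\nu_{1/2})$ on the whole torus has no boundary terms, and gives
\begin{equation}\label{eq:global}
\int_ID(Q_s;\T_n^d)ds\le C\big(n^d+|I|n^{d-2}+K_I(Q)\big).
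\end{equation}

\subsection{Flat laws}
Fix a time $t_*$ and a power of two $R\le n/20$ with $R^2\le t_*$. In the rest of this section and in Subsections \ref{sub:decay} and \ref{sub:holder}, scales $r,r'\le R$ are powers of two. Put $I_r=[t_*-r^2,t_*]$ and
\begin{align*}
\omega(r)&=\sup\big\{\h(\eta^U(s),\eta^{U'}(s')):s,s'\in I_r,\ U,U'\subset\La_r\text{ cubes of side}\ge\delta r\big\},\\
K^*_r(Q)&=\sum_{r\le r'\le R}(r/r')^dK_{I_{r'}}(Q).
\end{align*}
Inequality \eqref{eq:cond} holds for $K^*_r$, with $2\log N$ in place of $\log N$.

We say that $Q$ is \emph{$(r,a,\rho)$-flat} if $0<a\le2$, $a^2/8\le\rho\le1-a^2/8$, and $Q$-almost surely
\[
\h(\eta^r(t_*),\rho)\le a,\qquad\omega(r')\le ar'/r\quad\text{for all }r\le r'\le R .
\]
Projection onto $[a^2/8,1-a^2/8]$ moves a density by a distance at most $a/2$. So a suitable $\rho$ exists whenever $\eta^r(t_*)$ is deterministic under $Q$.

\begin{proposition}\label{prop:energy}
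Let $r_1\le r\le R/8$ and $a^2\ge\max(r/R,r^{-d})$. If $Q$ is $(r,a,\rho)$-flat, then
\[
\sup_{s\in I_r}H_\rho(Q_s;\La_r)+\int_{I_r}D(Q_s;\La_r)ds\le C\big(a^2r^d+K_r^*(Q)\big).
\]
\end{proposition}

\begin{proof}
Every measure is $(r',2,1/2)$-regular. Apply Lemma \ref{lem:cacc} with these parameters, $\zeta\equiv1$, $I=I_R$ and $r'=R,8R,\dots$, as long as $r'\le n/20$. Ending with \eqref{eq:global}, we get
\begin{equation}\label{eq:top}
\int_{I_R}D(Q_s;\La_R)ds\le C\big(R^d+K_{I_R}(Q)\big).
\end{equation}

Now let $r'=8^jr\le R/8$ and $a'=\min(2,ar'/r)$. Let $\rho'$ be the projection of $\rho$ onto $[a'^2/8,1-a'^2/8]$. Since $\h(\eta^{r''/2}(t_*),\eta^{r''}(t_*))\le\omega(r'')$ for every scale $r''$, flatness shows that $Q_s$ is $(r',a',\rho')$-regular for $s\in I_{8r'}$. Also $r'^2/n^2\le a'^3$. Apply Lemma \ref{lem:cacc} with $s_1=t_*-2r'^2$, $s_2\in I_{r'}$ and $\zeta(s)=\min(1,(s-s_1)/r'^2)$. Writing $X(r')=\int_{I_{r'}}D(Q_s;\La_{r'})ds$, we obtain
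\[
\max\Big(\sup_{s\in I_{r'}}H_{\rho'}(Q_s;\La_{r'}),\,X(r')\Big)\le\eps_0X(8r')+C\big(8^{j(d+2)}a^2r^d+K_{I_{8r'}}(Q)\big).
\]
Iterate from $j=0$, where $\rho'=\rho$, and end with \eqref{eq:top}. The last term of the iteration is at most $C(r/R)^{d+3}(R^d+K_{I_R}(Q))$, which is bounded by the right side of the proposition.
\end{proof}

\section{Regularity}\label{sec:reg}

In this section we prove Theorem \ref{thm:holder}, in a form that applies to all laws.

\subsection{The limit equation}
Consider a sequence, indexed by $j$, of laws $Q$ and parameters $n,r,a,\rho$ with $r\to\infty$ and $\rho\le1/2$. Put $M=a^2r^d$ and $\bar a=a\sqrt\rho$. We treat a local and a global situation together.
\begin{itemize}
\item[(L)] The hypotheses of Proposition \ref{prop:energy} hold and $r^2/(a^3n^2)\to0$. We set $\La=\La_r$, $O=(-1,1)^d$, $T=1$ and $K^*=K^*_r$. We shift time so that $I_r=[0,r^2]$.
\item[(G)] $r=n$, $a=2$ and $\rho=1/2$. We set $\La=\T_n^d$, $O=\T^d$ and $K^*=K_{[0,Tn^2]}$.
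\end{itemize}
By Proposition \ref{prop:energy} and \eqref{eq:global}, every law $Q'\ll Q$ satisfies
\begin{equation}\label{eq:H}
\sup_{s\le Tr^2}H_\rho(Q'_s;\La)+\int_0^{Tr^2}D(Q'_s;\La)ds\le C\big(M+K^*(Q')\big).
\end{equation}
In case (G), constants may depend on $T$.

\begin{lemma}\label{lem:limit}
Assume $K^*(Q)+\log r=o(M)$. Along a subsequence there are laws $\tilde Q\ll Q$ such that the functions
\[
u_j(t,z)=\bar a^{-1}\big(\tilde Q_{tr^2}(\eta_{\lfloor rz\rfloor})-\rho\big)
\]
are uniformly integrable on $O$ and converge weakly in $L^1(O)$, uniformly in $t\in[0,T]$. The limit $u$ is weakly continuous in $t$, and $\|u(t)\|_{L^1}\le C$. In case {\rm(L)}, $u$ satisfies \eqref{eq:DGN}. In case {\rm(G)}, $\rho+\bar au$ is a weak solution of the equation in \eqref{eq:pde}.
\end{lemma}

\begin{proof}
\emph{Step 1: conditioning.} Let $\kappa_j\to0$ so slowly that $\kappa_jr\to\infty$ and $\kappa_j^{-d-1}\log r=o(M)$. Divide $\La$ into boxes with sides of order $\kappa_jr$. Let $Z$ record the number of particles in each box at the times that are multiples of $\kappa_jr^2$. By \eqref{eq:cond}, some value $z$ satisfies $K^*(Q^z)=o(M)$. We take $\tilde Q=Q^z$ and drop the tilde. The left side of \eqref{eq:H} is now at most $CM$.

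\emph{Step 2: compactness.} Let $m_x=Q_s(\eta_x)$ and $D_b=D_b(Q_s;\La)$. By superadditivity of entropy, $\sum_{x\in\La}H(m_x|\rho)\le CM$. Put $v=|m_x-\rho|/\bar a$. Since $a^2\le8\rho$,
\[
H(m_x|\rho)\ge c|m_x-\rho|\log\Big(1+\frac{|m_x-\rho|}\rho\Big)\ge c'a^2v\log(1+v).
\]
Therefore $\int_O|u_j|\log(1+|u_j|)\le C$ for all $t$, and $\sum_{x\in\La}m_x\le C\rho r^d$. By \eqref{eq:odd},
\begin{equation}\label{eq:cur}
|Q_s(\tau_xW_i)|\le C(m_x+m_{x+e_i})^{1/2}D_{x,x+e_i}^{1/2}.
\end{equation}
We may assume $\rho\to\rho_\infty$ and $\bar a\to\bar a_\infty$.

Let $\phi$ be smooth on $[0,T]\times O$, with compact support in space. Below, $\phi$ and $\nabla\phi$ are evaluated at $(s/r^2,x/r)$. Let $g=0$ if $\rho_\infty=0$. Otherwise let $g$ be a fixed $\R^d$-valued local function, centered under $\nu_\rho$ by subtracting a constant. Apply \eqref{eq:lin} to
\[
G=\sum_x\phi\,(\eta_x-\rho)-r^{-1}\sum_x\nabla\phi\cdot\tau_xg,\qquad\lambda=\kappa a/\sqrt\rho,
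\]
with $\kappa$ small. Exchanges change $G$ by $O(1/r)$ and flips by $O(1)$. Since $r^2/n^2\le a^3\le C\rho$, we get $\int Q_s(\Gamma G)ds\le C_{\phi,g}\rho r^d$. The right side of \eqref{eq:lin} is thus at most $\bar ar^d(K^*/(\kappa M)+C_{\phi,g}\kappa)$. This is $o(\bar ar^d)$ if we let $\kappa\to0$ slowly.

By Pinsker's inequality, $\sum_x|Q_s(\tau_xg)|\le C_gar^d$. So the terms containing $g$ are negligible, except for $\Lex g$. By \eqref{eq:cur} we may replace the discrete gradient of $\phi$ by $r^{-1}\nabla\phi$. With $w=c_0(1-2\eta_0)$ we obtain, uniformly in $t_1\le t_2$,
\begin{multline}\label{eq:weak}
\Big[\int_Ou_j\phi\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int_Ou_j\partial_t\phi\\
=\frac1{\bar ar^d}\int_{t_1r^2}^{t_2r^2}\sum_xQ_s\Big[\frac1r\nabla\phi\cdot\tau_x(W-\Lex g)+\frac{\phi}{n^2}\tau_xw\Big]ds+o(1).
\end{multline}
Take $g=0$ and $\phi$ independent of time. Then \eqref{eq:cur} and \eqref{eq:H} give
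\begin{equation}\label{eq:equi}
\Big|\int_O(u_j(t_2)-u_j(t_1))\phi\Big|\le C_\phi|t_2-t_1|^{1/2}+o(1).
\end{equation}
Together with uniform integrability, this yields the convergence to some $u$. In case (L) the term with $w$ in \eqref{eq:weak} is $O(r^2/(\bar an^2))=o(1)$.

\emph{Step 3: the case $\rho_\infty=0$.} Let $c_i^\circ$ be the value of $c_{0,e_i}$ on the empty configuration. Write $W_i=c_i^\circ(\eta_0-\eta_{e_i})+W'_i$. The function $W'_i$ is odd under the exchange of $\eta_0$ and $\eta_{e_i}$. It vanishes outside the event $B$ that $\La_{r_0}$ contains at least two particles, and $\nu_\rho(B)\le C\rho^2$. The entropy inequality with parameter $\frac12\log(1/\rho)$, and superadditivity over disjoint translates, give
\[
\sum_xQ_s(\tau_x\mathbf 1_B)\le C\,\frac{M+r^d\rho^{3/2}}{\log(1/\rho)}=o(\rho r^d).
\]
By \eqref{eq:odd}, $W'$ contributes $o(1)$ to \eqref{eq:weak}. Summation by parts shows that $\partial_tu=\sum_ic_i^\circ\partial_i^2u$, so \eqref{eq:DGN} holds.

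\emph{Step 4: the case $\rho_\infty>0$, two blocks.} We have $(m_x-\rho)^2\le H(m_x|\rho)$ and $(m_x-m_y)^2\le D_{x,y}$. Hence $u_j$ is bounded in $L^\infty L^2$, and its discrete gradient is bounded in $L^2$. So $u\in L^\infty L^2\cap L^2H^1$, and the discrete gradients converge weakly to $\nabla u$.

Let $\bar m=\rho_\infty+\bar a_\infty u$, which takes values in $[0,1]$. Let $\bar m_\kappa$ be its convolution in space with a smooth probability kernel supported in $[-\kappa,\kappa]^d$. We claim that
\begin{equation}\label{eq:two}
\limsup_{j\to\infty}\frac1{r^{d+2}}\int_0^{Tr^2}\sum_xQ_s\Big[\big(\tau_x\eta^\ell-\bar m_\kappa(\tfrac s{r^2},\tfrac xr)\big)^2\Big]ds\le C(\ell^{-d}+\kappa),
\end{equation}
where $x/r$ ranges over a compact subset of $O$ and $\kappa$ is small.

Let $Y_x$ be the average of $\eta$ around $x$ with the same kernel, on the scale $\kappa r$. Expand $(\tau_x\eta^\ell-Y_x)^2$. The coefficients sum to zero, their absolute values sum to at most $4$, and the diagonal ones have total mass $O(\ell^{-d})$. Any pair $y\ne y'$ in $x+\La_{\kappa r}$ is carried to $\{x,x+e_1\}$ by at most $C\kappa r$ nearest neighbor transpositions, which we choose covariantly in $x$. By \eqref{eq:perm} and \eqref{eq:H}, the space-time average of $|Q_s(\eta_y\eta_{y'})-Q_s(\eta_x\eta_{x+e_1})|$, for fixed $y-x$ and $y'-x$, is at most $C\kappa r(M/r^{d+2})^{1/2}\le C\kappa$. This proves \eqref{eq:two} with $Y_x$ in place of $\bar m_\kappa$.

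It remains to show that $Y_{\lfloor rz\rfloor}(tr^2)\to\bar m_\kappa(t,z)$ in probability. The means converge by Step 2. At the nearest multiple $s'$ of $\kappa_jr^2$, the variable $Y(s')$ is deterministic up to $o(1)$, by Step 1. Suppose that $Y(tr^2)-Y(s')>c$ with probability at least $c$ along a subsequence, and condition on this event. By \eqref{eq:cond} the new laws still have $K^*=o(M)$, so \eqref{eq:H} and \eqref{eq:equi} apply to them. But \eqref{eq:equi} says that the mean of $Y(tr^2)-Y(s')$ tends to zero, a contradiction. The other sign is treated in the same way, and \eqref{eq:two} follows.

\emph{Step 5: the case $\rho_\infty>0$, the equation.} Choose $g$ by Lemma \ref{lem:grad}. In \eqref{eq:weak}, replace $W-\Lex g$ by its average over $\La_{\ell'}$. By \eqref{eq:odd} the error is $O(1/r)$. This average equals $V_{\ell,g,p}$ minus the average of $\sD(p)\nabla\eta$, and we take $p=\bar m_\kappa(s/r^2,x/r)$.

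Note that $\sum_xD(Q_s;x+\La_\ell)\le|\La_\ell|D(Q_s;\La)$. By Lemma \ref{lem:grad}, \eqref{eq:two} and the Cauchy--Schwarz inequality, the contribution of $V_{\ell,g,p}$ is at most
\[
\frac{C_\phi}{\bar ar^{d+1}}\Big\{\big((\kappa+\ell^{-d})r^{d+2}M\big)^{1/2}+C_{\ell,g}M\Big\}\le C_{\phi,\rho_\infty}(\kappa+\ell^{-d})^{1/2}+o(1).
\]
The remaining part converges to $-\iint\nabla\phi\cdot\sD(\bar m_\kappa)\nabla u$. Let $\ell\to\infty$ and then $\kappa\to0$. In case (L) we find $\partial_tu=\nabla\cdot(\sD(\bar m)\nabla u)$, so \eqref{eq:DGN} holds.

In case (G) there is also the term with $w$. By \eqref{eq:perm}, the marginal of $Q_s$ on $x+\La_\ell$ is within $C_\ell/n$ of its symmetrization, on average over $s$ and $x$. Under an exchangeable measure on $\La_\ell$, the means of $w$ and $F(\eta^\ell)$ differ by $O(\ell^{-d})$. By \eqref{eq:two}, this term therefore converges to $\bar a^{-1}\iint\phi F(\bar m)$.
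\end{proof}

\begin{corollary}\label{cor:hydro}
Let $Q^n$ be laws with $K_{[0,Tn^2]}(Q^n)=o(n^d)$, whose initial marginals are associated with $\rho_0$. Then their marginals at time $tn^2$ are associated with $\rho(t,\cdot)$, for every $t\le T$.
\end{corollary}

\begin{proof}
Otherwise, along a subsequence, $n^{-d}\sum_xG(x/n)\eta_x(tn^2)\ge\int G\rho(t,\cdot)+c$ with probability at least $c$, for some continuous $G$. Condition on this event, intersected with the event that the initial empirical measure lies in a slowly shrinking neighborhood of $\rho_0$. By \eqref{eq:cond}, Lemma \ref{lem:limit} applies in case (G). It produces a weak solution of \eqref{eq:pde} that differs from $\rho$ at time $t$, contradicting uniqueness.
\end{proof}

\subsection{Decay of the oscillation}\label{sub:decay}

\begin{lemma}\label{lem:decay}
There are a power of two $\theta\le1/8$ and $c_1>0$ with the following property. Suppose that $Q$ is $(r,a,\rho)$-flat, that $r/R\le c_1a^2$, and that $\omega(\theta r)>a/4$ $Q$-almost surely. Then
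\[
c_1a^2r^d\le K_r^*(Q)+1+\log r .
\]
\end{lemma}

\begin{proof}
Fix $\theta$, and suppose the statement fails for $c_1=1/j$, $j\ge1$. Then $r\to\infty$ and $K_r^*(Q)+\log r=o(M)$. Also $r^2/(a^3n^2)\le c_1^2a\to0$. We may assume $\rho\le1/2$, so we are in situation (L).

Divide $I_r$ into intervals of length $r^{-d}$. For the Markov process, the number of jumps affecting $\La_r$ in one interval is dominated by a Poisson variable of bounded mean. So the probability that some interval contains more than $c'M$ such jumps is at most $Cr^{d+2}e^{-c'M}$. By the entropy inequality, this event has $Q$-probability $o(1)$ for each fixed $c'>0$. Choose $c'$ so small that $c'M$ jumps move the density of a cube of side $\delta\theta r$ by a distance at most $a/16$.

With probability $1-o(1)$, there are then grid times $s_1,s_2\in I_{\theta r}$ and cubes $U_1,U_2\subset\La_{\theta r}$, of side at least $\delta\theta r$, such that
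\begin{equation}\label{eq:gap}
\h(\rho_1,\rho_2)\ge a/8,\qquad\rho_i=\eta^{U_i}(s_i).
\end{equation}
The data $(s_i,U_i,\rho_i)$ take at most $r^C$ values. By \eqref{eq:cond} we can condition on one value and keep $K^*_r=o(M)$.

Apply Lemma \ref{lem:limit} to the conditioned laws. Up to $o(1)$, the number $(\rho_i-\rho)/\bar a$ is the average of $u_j$ over a cube of side at least $\delta\theta$ in a time slice of $\mathcal B_\theta$. By uniform integrability and \eqref{eq:DGN}, for large $j$,
\[
|\rho_i-\rho|\le C_1\bar a,\qquad|\rho_1-\rho_2|\le C_1\theta^{\alpha_0}\bar a,
\]
where $C_1$ does not depend on $\theta$. If $C_1\bar a\le\rho/2$, then $\rho_i\in[\rho/2,3/4]$ and $\h(\rho_1,\rho_2)^2\le C|\rho_1-\rho_2|^2/\rho\le C\theta^{2\alpha_0}a^2$. Otherwise $\bar a\le2C_1a^2$, and $\h(\rho_1,\rho_2)^2\le2|\rho_1-\rho_2|\le C\theta^{\alpha_0}a^2$. For small $\theta$ both bounds contradict \eqref{eq:gap}.
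\end{proof}

\subsection{Proof of Theorem \ref{thm:holder}}\label{sub:holder}
Define $\alpha\le1/3$ by $\theta^\alpha=1/2$, and put
\[
\omega^*(r)=\max_{r\le r'\le R}(r/r')^\alpha\omega(r'),\qquad B_r(Q)=r^d(r/R)^{2\alpha}+\log r+K_r^*(Q).
\]

\begin{proposition}\label{prop:main}
For every law $Q$ and $2\le r\le R$,
\begin{equation}\label{eq:main1}
E_Q[\omega^*(r)^2]\le Cr^{-d}B_r(Q).
\end{equation}
If $r_1\le r\le R/8$, there are a finite-valued function $Z$ of the path and densities $\rho(z)\in(0,1)$ such that $E_Q[(\rho(Z)-\eta^r(t_*))^2]\le Cr^{-d}B_r(Q)$ and
\begin{equation}\label{eq:main2}
\sum_zQ(Z=z)\sup_{s\in I_r}H_{\rho(z)}(Q^z_s;\La_r)+\int_{I_r}D(Q_s;\La_r)ds\le CB_r(Q).
\end{equation}
\end{proposition}

\begin{proof}
For a scale $\ell$, let $A_\ell$ be the event that
\[
\omega(\ell)>C_2(\ell/R)^{1/2}+\ell^{-d/2}\quad\text{and}\quad\omega(r')\le\omega(\ell)(r'/\ell)^\alpha\ \text{ for all }\ell\le r'\le R .
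\]
Take $C_2$ large. Then $A_\ell$ is empty unless $\hat r=\ell/\theta\le R$. On $A_\ell$, let $a$ be the smallest power of two that is at least $\min(2,2\omega(\ell))$. Then $\omega(\ell)\le a$, $\omega(\theta\hat r)>a/4$ and $\hat r/R\le c_1a^2$. Also $\omega(r')\le ar'/\hat r$ for $r'\ge\hat r$.

Let $Z$ be the pair $(a,\eta^{\hat r}(t_*))$ on $A_\ell$, and a dummy value elsewhere. It takes at most $\ell^C$ values. For each value other than the dummy one, $Q^z$ satisfies the hypotheses of Lemma \ref{lem:decay} at scale $\hat r$. Averaging the conclusion with \eqref{eq:cond} gives
\[
E_Q[\omega(\ell)^2;A_\ell]\le C\ell^{-d}\big(\log\ell+K^*_\ell(Q)\big).
\]
By looking at a scale $\ell$ where the maximum defining $\omega^*(r)$ is attained, we find
\[
\omega^*(r)^2\le C(r/R)^{2\alpha}+Cr^{-d}+\sum_{r\le\ell\le R}(r/\ell)^{2\alpha}\omega(\ell)^2\mathbf 1_{A_\ell}.
\]
Since $\ell^{-d}K_\ell^*\le r^{-d}K_r^*$, this proves \eqref{eq:main1}.

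For the second part, let $a$ be the smallest power of two that is at least $\max(\omega^*(r),(r/R)^{1/2},r^{-d/2})$. Let $Z=(a,\eta^r(t_*))$, and let $\rho(Z)$ be the projection of $\eta^r(t_*)$ onto $[a^2/8,1-a^2/8]$. Each $Q^z$ is flat. Average Proposition \ref{prop:energy}, using \eqref{eq:cond}, \eqref{eq:main1} and the convexity of $D$.
\end{proof}

Now take $t_*=t$ and $Q=\P(\cdot\,|\,\omega^*(r)>y)$. Then \eqref{eq:main1} gives
\[
y^2\le C(r/R)^{2\alpha}+Cr^{-d}\big(\log r-\log\P(\omega^*(r)>y)\big),
\]
which is Theorem \ref{thm:holder}. \qed

We record a consequence. If $\ell/2\le\ell'\le\ell$, then $|\eta^{\ell'}(t_*)-\eta^\ell(t_*)|\le\omega(\ell)$. Hence, for real numbers $r\le\ell_1\le\ell_2\le R$,
\begin{equation}\label{eq:tele}
|\eta^{\ell_1}(t_*)-\eta^{\ell_2}(t_*)|\le2\sum_{r\le r'\le\min(2\ell_2,R)}\omega(r').
\end{equation}

\section{Local equilibrium}\label{sec:local}

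This section contains the proofs of Theorems \ref{thm:rate} and \ref{thm:local}. Proposition \ref{prop:main} shows that the entropy in a polynomially large box is only logarithmic. We first show that the dynamics forgets such an amount of entropy quickly.

\subsection{Relaxation from small entropy}
Regard $\La_r$ as a torus, and let $P_s$ be the semigroup of $\Lex$ on it. Let $S=\sqrt r$, with $r$ large.

\begin{lemma}\label{lem:relax}
Let $f:\{0,1\}^{\La_k}\to[-1,1]$ with $k^{d+1}\le S^{1/16}$. For every $\rho\in(0,1)$ and every probability measure $\mu$,
\[
\mu\big(|P_Sf-\varphi_f(\rho)|\big)\le CS^{-1/16}\big(1+H_\rho(\mu;\La_r)\big).
\]
\end{lemma}

\begin{proof}
Let $A=\{P_Sf-\varphi_f(\rho)>\eps\}$, and suppose $\nu_\rho(A)=e^{-h}>0$. We show that $\eps\le C(h+2)S^{-1/16}$. The same bound for $-f$ then shows that $S^{1/16}|P_Sf-\varphi_f(\rho)|$ has a uniform exponential tail under $\nu_\rho$. The lemma follows from the entropy inequality.

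Let $\mu_s=\nu_\rho(\cdot|A)P_s$. By Stein's theorem \cite[Chapter III, Section 2]{St}, a symmetric Markov semigroup extends to an analytic family of contractions of $L^p$, $p\ge2$, in the sector $|\arg z|<\pi/p$. Cauchy's formula gives $\|\Lex P_sf\|_p\le Cp/s$. By H\"older's inequality with $p=h+2$,
\[
\Big|\frac d{ds}\mu_s(f)\Big|\le e^{h/p}\|\Lex P_sf\|_p\le C(h+2)/s .
\]
The initial entropy is $h$, so $\int_0^\infty D(\mu_s;\La_r)ds\le Ch$. Hence some $s\in[S-\sqrt S,S]$ satisfies $D(\mu_s;\La_r)\le Ch/\sqrt S$.

Consider $N=\lfloor S^{1/8}\rfloor$ consecutive disjoint translates of $\La_k$ along an axis. On one of them the entropy of $\mu_s$ is at most $h/N$. That translate is exchanged with $\La_k$ by at most $Ck^{d+1}N$ nearest neighbor transpositions. By \eqref{eq:perm} and Pinsker's inequality,
\[
\eps\le\mu_S(f)-\varphi_f(\rho)\le C\frac{h+2}{\sqrt S}+Ck^{d+1}N\frac{\sqrt h}{S^{1/4}}+C\sqrt{\frac hN}\le C(h+2)S^{-1/16}.\qedhere
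\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}
We may assume that $R$ is a large power of two. Let $r$ be a power of two within a factor two of $R^{2\alpha/(d+2\alpha)}$. Then $r\le\sqrt R$, $r^d\le CR^{2/3}$ and $B_r(\P)\le C\log r$. For small $\gamma$ the theorem is trivial unless $k^{d+1}\le S^{1/16}$, so we assume this.

On the time interval $[t-S,t]$, couple the process with the exchange dynamics on the torus $\La_r$, using the same Poisson clocks. A flip occurs in $\La_r$ with probability at most $Cr^dS/n^2$. Since the rates are bounded and have finite range, a discrepancy travels from the boundary of $\La_r$ to $\La_k$ with probability at most $Ce^{-cr}$. By the Markov property,
\[
\big|\E[f(\eta(t))]-\E\big[(P_Sf)(\eta(t-S)|_{\La_r})\big]\big|\le C/R .
\]
Apply \eqref{eq:main2} with $Q=\P$ and $t_*=t$. It writes the law of $\eta(t-S)|_{\La_r}$ as a mixture of measures whose entropies with respect to $\nu_{\rho(z)}$ have mean at most $C\log r$. By Lemma \ref{lem:relax},
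\[
\big|\E[f(\eta(t))]-\E[\varphi_f(\rho(Z))]\big|\le CS^{-1/16}\log r .
\]
By Proposition \ref{prop:main} and \eqref{eq:tele},
\[
\E|\rho(Z)-\eta^\ell(t)|\le C(\ell/R)^\alpha+C(r^{-d}\log r)^{1/2}.
\]
The function $\varphi_f$ is Lipschitz with constant $2|\La_k|$. Since $r$ is a positive power of $R$, the theorem follows for small $\gamma$. \qed

\subsection{Proof of Theorem \ref{thm:local}}
Apply Theorem \ref{thm:rate} to the translated process, with $R=n\min(\sqrt t,1/20)$ and $\ell=\kappa R$. By Corollary \ref{cor:hydro}, $\tau_{x_n}\eta^\ell(tn^2)$ converges in probability to the average of $\rho(t,\cdot)$ over a cube of side $O(\kappa)$ centered at $u$. Let $\kappa\to0$ and use the continuity of $\rho(t,\cdot)$. This proves the first assertion.

For the second, replace $f(\eta(tn^2))$ by its time average over $[tn^2,tn^2+S]$, with $S$ fixed. The integral changes by $O(S/n^2)$. By the first assertion and finite speed of propagation, this average converges in law to the corresponding average for the stationary exchange process on $\Z^d$ with density $\rho(t,0)$. That process is ergodic, because its invariant functions are invariant under finite permutations. We conclude by dominated convergence, letting $n\to\infty$ and then $S\to\infty$. \qed

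\section{Large deviations}\label{sec:ldp}

In this section $d\ge3$. We study measures of finite energy in Subsection \ref{sub:finite}, prove the two bounds of Theorem \ref{thm:ldp} in Subsections \ref{sub:upper} and \ref{sub:lower}, and then deduce Corollary \ref{cor:add}.

\subsection{Measures of finite energy}\label{sub:finite}
For a probability measure $m$ on $\Omega$, the Donsker--Varadhan functional is
\[
\cJ(m)=\sup_{G\text{ local}}\big\{-m(e^{-G}\Lex e^G)\big\}.
\]
It is convex and vanishes at $\nu_\rho$. Put $D_b=\h(m,m^b)^2$. By martingale convergence, $D_b$ is the increasing limit of $D_b(m;\La_r)$, and $\cE(m)$ is that of $\cE(m;r)$. In particular $\cE$ is convex and lower semicontinuous, and it is comparable to $\sum_bD_b$.

Let $q=2d/(d-2)$. We use the Sobolev inequality on $\Z^d$: if $\|\nabla v\|_2<\infty$, there is a constant $v_\infty$ with $\|v-v_\infty\|_q\le C\|\nabla v\|_2$.

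\begin{lemma}\label{lem:finite}
Let $m$ have density $\rho\in(0,1)$, and let $\cE(m)<\infty$.
\begin{itemize}
\item[(i)] $\cE(m)\le\cJ(m)$.
\item[(ii)] There are probability measures $m^{(r)}=f_r\nu_\rho$, with $f_r$ depending only on $\La_{3r}$, such that $m^{(r)}\to m$ and $\limsup_r\cE(m^{(r)})\le\cE(m)$. Moreover $\cE(m^{(r)})\le C_\rho\cE(m)$, where $C_\rho$ is locally bounded in $\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\notin A$ put $s_x(A)^2=m[\h(m(\eta_x=1|\eta_A),\rho)^2]$. This is the squared distance, on $A\cup\{x\}$, between $m$ and the measure obtained by resampling $\eta_x$ with density $\rho$. It increases with $A$. Let $s_x=s_x(\Z^d\setminus\{x\})$. We first show that
\begin{equation}\label{eq:s}
\|s\|_q^2\le C\cE(m).
\end{equation}
Let $b=\{x,y\}$. The triangle inequality and data processing give
\begin{align*}
|s_x(A)-s_y(A)|&\le\sqrt{D_b}&&\text{if }x,y\notin A,\\
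|s_x(A\setminus\{x\})-s_y(A\setminus\{y\})|&\le2\sqrt{D_b}&&\text{if }x,y\in A .
\end{align*}
Taking $A=\Z^d$ and using the Sobolev inequality, we see that it is enough to prove $s_\infty=0$.

Let $A$ be a box. For each value $\xi$ of $\eta_A$ with positive probability, the function $y\mapsto m(\eta_y=1|\eta_A=\xi)$ has a square summable gradient. So it has a limit at infinity, and this limit is $\rho$ because $m$ has density $\rho$. Hence $s_y(A)\to0$ as $y\to\infty$.

Let $x_0,x_1,\dots$ be a path with steps in $\{e_1,\dots,e_d\}$, starting in $A$. It leaves $A$ exactly once. The two inequalities above, together with monotonicity in $A$ at the exit step, give $s_{x_0}(A\setminus\{x_0\})\le2\sum_i\sqrt{D_{x_i,x_{i+1}}}$. Letting $A\uparrow\Z^d$, we get the same bound for $s_{x_0}$. Now take the random path from the origin given by P\'olya's urn with $d$ colors. Its position after $k$ steps is uniform, so it visits $x$ with probability at most $C(1+|x|)^{1-d}$. This bound is square summable since $d\ge3$. So $\sum_i\sqrt{D_{x_i,x_{i+1}}}<\infty$ for some path. Along that path $s_{x_i}\to0$, which proves \eqref{eq:s}.

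By H\"older's inequality and \eqref{eq:s}, the quantity
\[
\eps_r=r^{-2}\sum_{x\in\La_{3r}\setminus\La_r}s_x^2+\sum_{b\not\subset\La_r}D_b
\]
tends to zero and is at most $C\cE(m)$.

(i) Suppose first that $m$ has strictly positive marginals. We have $\Psi(p)\le C_\rho\h(p,\rho)^2$, so $r^{-2}\Sigma(m)\le C_\rho\eps_r$. Lemma \ref{lem:flux} with $\sigma=1/2$ gives $\cJ(m)\ge\beta\cE(m;r)-C_{\beta,\rho}\eps_r$. Let $r\to\infty$ and then $\beta\to1$. In general, apply this to $(1-\eps)m+\eps\nu_\rho$, and use the convexity of $\cJ$ and the lower semicontinuity of $\cE$.

(ii) Let $\psi_x=\min(1,(|x|_\infty-r-r_0)_+/r)$. Let $R^\psi$ be the kernel that resamples each $\eta_x$ with density $\rho$, independently with probability $\psi_x^2$. Put $m^{(r)}=R^\psi m$. By data processing, a bond $b\subset\La_r$ contributes no more to $\cE(m^{(r)})$ than to $\cE(m)$. For any $b=\{x,y\}$ we have $(R^\psi m)^b=R^{\psi^b}m^b$, where $\psi^b$ is $\psi$ with its values at $x$ and $y$ exchanged. Hence
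\[
\h(m^{(r)},(m^{(r)})^b)\le\sqrt{D_b}+\h(R^\psi m,R^{\psi^b}m).
\]
Change $\psi$ at one site at a time, and remove the resampling at the other sites by data processing. The derivative in $v\in[0,1]$ of $\sqrt{(1-v^2)p+v^2\rho}$ is at most $|p-\rho|/\sqrt\rho$ in absolute value, and similarly for holes. So the last distance is at most $C_\rho|\psi_x-\psi_y|(s_x+s_y)$. Summing over $b$ gives $\cE(m^{(r)})\le\cE(m)+C_\rho\eps_r$.
\end{proof}

\subsection{Upper bound}\label{sub:upper}
Define
\[
\cI^-(\Pi)=\sup_{\mathcal O\ni\Pi}\ \liminf_{n\to\infty}\big\{-n^{-2}\log\P(\Pi^n\in\mathcal O)\big\},
\]
where the supremum is over open sets. This function is lower semicontinuous. Since $\mathcal M$ is compact, the upper bound holds with $\cI^-$ as rate function. So it is enough to prove $\cI\le\cI^-$.

Let $\Pi=dt\otimes m_t$ with $\cI^-(\Pi)<\infty$. Along a subsequence there are neighborhoods $\mathcal O_n$ shrinking to $\Pi$ such that $\P(\Pi^n\in\mathcal O_n)\ge\exp\{-n^2(\cI^-(\Pi)+o(1))\}$. Let $Q=\P(\cdot|\Pi^n\in\mathcal O_n)$. Then
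\[
dt\otimes Q_{tn^2}\to\Pi,\qquad K_{[0,Tn^2]}(Q)\le n^2(\cI^-(\Pi)+o(1)).
\]

Let $G_t$ be a step function of $t$ with values in the local functions. Apply \eqref{eq:exp} on each step, add, divide by $n^2$ and let $n\to\infty$. This gives $-\int_0^Tm_t(e^{-G_t}\Lex e^{G_t})dt\le\cI^-(\Pi)$. The supremum defining $\cJ$ can be taken over a countable family. Approximating measurable sets of times by finite unions of intervals, we obtain
\begin{equation}\label{eq:DV}
\int_0^T\cJ(m_t)dt\le\cI^-(\Pi).
\end{equation}

Fix $t_0>0$, and let $R$ be the largest power of two below $n\min(\sqrt{t_0},1/20)$. We apply Proposition \ref{prop:main} with $t_*=tn^2$ and integrate over $t\in[t_0,T]$. Constants may now depend on $T$ and $\cI^-(\Pi)$. By superadditivity, $\int_{t_0}^TK_{I_{r'}}(Q)dt\le Cr'^2$. Since $d\ge3$, the sum defining $K_r^*$ is then dominated by its first term, and
\begin{equation}\label{eq:B}
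\int_{t_0}^TB_r(Q)dt\le C\big(r^d(r/R)^{2\alpha}+r^2\big).
\end{equation}
Insert this in \eqref{eq:main2}, divide by $r^2$, and let $n\to\infty$ with $r$ fixed. By lower semicontinuity, $\int_{t_0}^TD(m_t;\La_r)dt\le C$ uniformly in $r$. Hence $\cE(m_t)<\infty$ for almost every $t$.

Next, \eqref{eq:main1}, \eqref{eq:tele} and \eqref{eq:B} give, for small $\kappa$,
\[
\int_{t_0}^TE_Q\Big[\max_{r\le\ell\le2r}|\eta^\ell(tn^2)-\eta^{\kappa R}(tn^2)|\Big]dt\le C\big(r^{1-d/2}+\kappa^\alpha\big).
\]
We have $Q\le e^{Cn^2}\P$, so the initial marginals of $Q$ are associated with $\rho_0$. Also $K_{[0,Tn^2]}(Q)=o(n^d)$. Thus Corollary \ref{cor:hydro} applies to $Q$. Letting $n\to\infty$ and then $\kappa\to0$, we find
\[
\int_{t_0}^Tm_t\Big(\max_{r\le\ell\le2r}|\eta^\ell-\rho(t,0)|\Big)dt\le Cr^{1-d/2}.
\]
This is summable over powers of two. So $m_t$ has density $\rho(t,0)\in(0,1)$ for almost every $t$. Lemma \ref{lem:finite}(i) and \eqref{eq:DV} now give $\cI(\Pi)\le\cI^-(\Pi)$.

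\subsection{Lower bound}\label{sub:lower}
Let $G_t(\eta)$ be $C^1$ in $t\in[0,T]$ and depend on a fixed finite set of sites. Let $\Pi^G\in\mathcal M$ have $m_t$ proportional to $e^{2G_t}\nu_{\rho(t,0)}$. The functional
\[
\Phi(\Pi)=\int_0^Tm_t(e^{-G_t}\Lex e^{G_t})dt
\]
is bounded and continuous on $\mathcal M$. Expanding the square shows that, for any $m$ and any local $G$,
\[
\cE(m)+m(e^{-G}\Lex e^G)=\frac12\sum_b\int c_b\Big(e^{-\pi_bG/2}\sqrt{dm^b}-e^{\pi_bG/2}\sqrt{dm}\Big)^2 .
\]
The right side vanishes if and only if $e^{-2G}m$ is exchangeable. By de Finetti's theorem, $\cI+\Phi$ therefore vanishes at $\Pi^G$ and is strictly positive elsewhere.

Let $Q$ be the law obtained by tilting $\P$ with the exponential martingale of $G_{s/n^2}$. The Glauber part and the time derivative contribute $O(1)$ to the exponent, so
\[
\frac{dQ}{d\P}=\exp\{-n^2\Phi(\Pi^n)+O(1)\}.
\]
Let $\mathcal O$ be an open neighborhood of $\Pi^G$. By the upper bound and Varadhan's lemma,
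\[
\limsup_{n\to\infty}n^{-2}\log Q(\Pi^n\notin\mathcal O)\le-\inf_{\mathcal M\setminus\mathcal O}(\cI^-+\Phi).
\]
The infimum is strictly positive, because $\cI^-+\Phi\ge\cI+\Phi$ is lower semicontinuous and the set is compact. Hence $Q(\Pi^n\in\mathcal O)\to1$ for every such $\mathcal O$. Shrinking the neighborhood, we obtain
\[
\liminf_{n\to\infty}n^{-2}\log\P(\Pi^n\in\mathcal O)\ge\Phi(\Pi^G)=-\cI(\Pi^G).
\]

It remains to approximate any $\Pi$ with $\cI(\Pi)<\infty$ by measures $\Pi^G$, with $\limsup\cI(\Pi^G)\le\cI(\Pi)$. First replace $m_t$ by $\nu_{\rho(t,0)}$ for $t<t_0$, which lowers $\cI$. On $[t_0,T]$ the density $\rho(t,0)$ stays in a compact subset of $(0,1)$. There we replace $m_t$ by $(1-\eps)m_t^{(r)}+\eps\nu_{\rho(t,0)}$. By Lemma \ref{lem:finite}(ii), dominated convergence and convexity, this raises $\cI$ by at most $o(1)$ as $r\to\infty$. The resulting measures are $e^{2G_t}\nu_{\rho(t,0)}$, where $G$ is bounded, measurable in $t$, and depends only on $\La_{3r}$. Finally, mollify $G$ in time. Both $\Pi^G$ and $\cI(\Pi^G)$ converge, by dominated convergence.

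This proves the lower bound. It implies $\cI^-\le\cI$. Thus $\cI=\cI^-$ is lower semicontinuous, and the proof of Theorem \ref{thm:ldp} is complete. \qed

\subsection{Proof of Corollary \ref{cor:add}}
The map sending $\Pi$ to the path $t\mapsto\int_0^tm_s(f)ds$ is continuous from $\mathcal M$ to $C([0,T],\R)$, so the contraction principle applies. The constraints on $m_t$ are Borel and act separately at each time. By measurable selection, the infimum can therefore be taken inside the time integral.

In the same way, Varadhan's lemma gives the second formula with $\lambda_f(\rho)$ replaced by the supremum of $m(f)-\cE(m)$ over measures $m$ of density $\rho$. By Lemma \ref{lem:finite}(ii), it is enough to consider $m=g^2\nu_\rho$ with $g\ge0$ local and $\nu_\rho(g^2)=1$. For such $m$ we have $m(f)-\cE(m)=\nu_\rho(g(\Lex+f)g)$. Local functions form a core for $\Lex$, and replacing $g$ by $|g|$ does not decrease this expression. So the supremum is $\lambda_f(\rho)$. \qed

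\appendix
\section{Calculations}

\subsection{Proof of \eqref{eq:b1} and \eqref{eq:b2}}\label{app:bonds}
Let $b\subset\La_k$, and let $f$ be the density of $\mu_{\La_{3r}}$ with respect to $\nu_\rho$. Put $g=\sqrt{f_k}$ and $v=\nu_\rho(c_bf\,|\,\eta_{\La_k})^{1/2}$, so that $c_-g^2\le v^2\le c_+g^2$. The left side of \eqref{eq:b1} equals
\[
\nu_\rho\big[(v^2/g)\,\pi_bg\big]=-\tfrac12\nu_\rho\big[\pi_b(v^2/g)\,\pi_bg\big].
\]
By data processing, $\nu_\rho[(\pi_bg)^2]\le D_b$ and $\nu_\rho[(\pi_bv)^2]\le c_+D_b$. The map $(v,g)\mapsto v^2/g$ is Lipschitz on the cone $0\le v\le\sqrt{c_+}\,g$. This proves \eqref{eq:b1}.

Now let $b=\{x,y\}$ with $x\in\La_k$ and $y\notin\La_k$. Condition on the configuration $\xi$ in $\La_k\setminus\{x\}$. Put $p=p_x$ and
\[
X=\log\frac{p(1-\rho)}{(1-p)\rho},\qquad A=\mu\big(c_b\eta_x(1-\eta_y)|\xi\big),\qquad B=\mu\big(c_b(1-\eta_x)\eta_y|\xi\big).
\]
Then $A\le c_+p$ and $B\le c_+(1-p)$. By data processing, $\Delta=\sqrt A-\sqrt B$ satisfies $\mu(\Delta^2)\le c_+D_b$. The left side of \eqref{eq:b2} is the mean of
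\[
Y=A(e^{-wX}-1)+B(e^{wX}-1).
\]
For large $r$ we have $w\le1/8$ and $\rho^{-w}\le2$.

If $X\ge0$, then $B-A\le2\sqrt B|\Delta|$ gives
\[
Y=(B-A)(1-e^{-wX})+B(e^{wX}+e^{-wX}-2)\le\sigma\Delta^2+2\sigma^{-1}w^2BX^2e^{wX}.
\]
If $X<0$, the same bound holds with $A$ in place of $B$ and $|X|$ in place of $X$. We distinguish three ranges of $p$.
\begin{itemize}
\item For $p<\rho$ we have $|X|\le2\log(\rho/p)$. Hence
\[
AX^2e^{w|X|}\le Cp(\rho/p)^{1/4}\log^2(\rho/p)\le C(\sqrt\rho-\sqrt p)^2 .
\]
\item For $\rho\le p\le3/4$ we have $X\le5\log(p/\rho)$, $e^{wX}\le C$ and $B\le2c_+p+2\Delta^2$. Hence
\[
BX^2e^{wX}\le C\Psi(p)+C\Delta^2\log^2r .
\]
\item For $p>3/4$ we have $BX^2e^{wX}\le C(1-p)^{7/8}X^2\le C\log^2(1/\rho)\le C\Psi(p)$.
\end{itemize}
Taking the mean proves \eqref{eq:b2}.

\subsection{Proof of \eqref{eq:det}}\label{app:trace}
All norms are in $\ell^2(U)$, and $S$ is the face under consideration. Summing along the lines normal to $S$ gives, for any function $v$ on $U$,
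\begin{equation}\label{eq:tr}
\sum_Sv^2\le\ell^{-1}\|v\|^2+2\|v\|\,\|\nabla v\| .
\end{equation}
Let $v=\sqrt q$, and denote averages over $U$ by a bar. The Poincar\'e inequality and \eqref{eq:tr} give $\sum_S(v-\bar v)^2\le C\ell\|\nabla v\|^2$. They also give $(\sqrt{\bar q}-\bar v)^2\le\bar q-\bar v^2\le C\ell^{2-d}\|\nabla v\|^2$. The same holds for $\sqrt{1-q}$. Since $\h(\bar q,\rho)\le30a$, this proves \eqref{eq:det} for the part $\h(q_y,\rho)^2$ of $\Psi$.

Since $a^2\le8\rho$, we have $\bar q\le C_3\rho$ for a constant $C_3\ge1$. For $i\ge1$ let $v_i=(v-2^i\sqrt{C_3\rho})_+$. By Markov's inequality, its support has at most $4^{-i}\ell^d$ points. The Faber--Krahn inequality in a cube states that $\|v_i\|\le C|\operatorname{supp}v_i|^{1/d}\|\nabla v_i\|$ when the support fills at most half of the cube. With \eqref{eq:tr}, it gives
\[
\sum_Sv_i^2\le C4^{-i/d}\ell\|\nabla v\|^2 .
\]
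Finally, we have the pointwise bound
\[
q\log_+^2(q/\rho)\le C\h(q,\rho)^2+C\sum_{i\ge1}i^2v_i^2 .
\]
Indeed, the first term suffices when $q<16C_3\rho$. When $2^{i+1}\le\sqrt{q/(C_3\rho)}<2^{i+2}$, we have $v_i\ge v/2$ and $\log(q/\rho)\le Ci$. Since $\sum_ii^24^{-i/d}<\infty$, inequality \eqref{eq:det} follows.

\end{document}
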